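\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\HH{{\mathbb H}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\SL{\mathrm{SL}_2(\R)}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Cantor spectrum and superlinear complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity at which Simon's subshift conjecture for Schr\"odinger operators starts to fail. Given positive numbers $p_n$ with $n/p_n\to0$, we construct an aperiodic minimal subshift of complexity $o(p_n)$ over which the spectrum of every locally constant potential is the closure of its interior. In contrast, aperiodic minimal subshifts of non-superlinear complexity always have spectrum of Lebesgue measure zero. So do aperiodic subshifts of polynomial complexity with at most countably many ergodic measures. This gives zero measure spectrum for all non-trivial step functions over all minimal translations and skew-shifts of tori.
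\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A bounded real sequence $y=(y_n)_{n\in\Z}$ defines the Schr\"odinger operator
\[(H_y\psi)(n)=\psi(n+1)+\psi(n-1)+y_n\psi(n)\]
on $\ell^2(\Z)$. The usual one-dimensional model of a quasicrystal takes $y$ in an aperiodic minimal subshift $Y$ whose letters are real numbers. The spectrum is then the same set $\Sigma(Y)$ for all $y\in Y$. It is a Cantor set of Lebesgue measure zero for Sturmian subshifts \cite{Su,BIST} and for primitive substitutions \cite{Le,LTWW}. Damanik and Lenz \cite{DL1} obtained the same conclusion under \emph{Boshernitzan's condition}, which asks for an invariant measure giving mass at least $c/n$ to each non-empty cylinder of length $n$, for some $c>0$ and infinitely many $n$. Simon conjectured, in the setting of orthogonal polynomials on the circle, that the spectrum has measure zero for every aperiodic minimal subshift \cite[Section 12.8]{Si}. Avila, Damanik and Zhang \cite{ADZ} disproved this conjecture and also its Schr\"odinger version, which is the one considered here.

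Two questions remain. The first is whether $\Sigma(Y)$ is at least always a Cantor set. The construction of \cite{ADZ} gives up a small set of energies at each stage, and yields positive measure rather than intervals. The second is how complex a counterexample has to be, as measured by the number $p_Y(n)$ of words of length $n$ in $Y$. Boshernitzan's condition implies unique ergodicity and \emph{non-superlinear complexity}, that is, $\liminf p_Y(n)/n<\infty$. It fails, however, for some codings of rotations and of interval exchanges \cite{DL2}. Particular families beyond this condition are treated in \cite{LQ,GLNS}, but to our knowledge the conjecture was open for linear complexity, and no aperiodic minimal subshift with an interval in its spectrum was known.

We answer both questions. If $(X,S)$ is a subshift and $f\colon X\to\R$ is locally constant, let $X_f$ be the subshift formed by the potentials $(f(S^nx))_{n\in\Z}$, $x\in X$.

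\begin{theorem}\label{thm:intervals}
Let $\cA\subset\R$ be a finite set with at least two elements, let $\varepsilon>0$, and let $p_n$ be positive numbers with $n/p_n\to0$. There is an aperiodic minimal subshift $X\subset\cA^\Z$ with the following properties.
\begin{enumerate}
\item $p_X(n)/p_n\to0$.
\item For every locally constant $f\colon X\to\R$, the set $\Sigma(X_f)$ is the closure of its interior.
\item $\Sigma(X)$ contains finitely many intervals which cover $\cA+[-2,2]$ up to a set of measure less than $\varepsilon$.
\end{enumerate}
\end{theorem}

The spectrum of any subshift of $\cA^\Z$ lies in $\cA+[-2,2]$, so $\Sigma(X)$ is almost as large as it could be. The assumption on $p_n$ cannot be weakened.

\begin{theorem}\label{thm:rank}
Let $X$ be a minimal subshift of non-superlinear complexity or, more generally, of finite topological rank. If $f\colon X\to\R$ is locally constant and $X_f$ is aperiodic, then $\Sigma(X_f)$ is a Cantor set of Lebesgue measure zero.
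\end{theorem}

This applies, with no exceptional parameters, to Arnoux--Rauzy subshifts and to the aperiodic codings of irrational rotations and minimal interval exchanges by half-open intervals. Together, the two theorems locate the threshold exactly.

\begin{theorem}\label{thm:threshold}
For a sequence of positive numbers $p_n$, the following are equivalent.
\begin{enumerate}
\item $\liminf p_n/n<\infty$.
\item $\Sigma(Y)$ has measure zero for every aperiodic minimal $Y$ with $p_Y(n)=O(p_n)$.
\item $\Sigma(Y)$ is a Cantor set for every aperiodic minimal $Y$ with $p_Y(n)=O(p_n)$.
\end{enumerate}
\end{theorem}

\subsection*{Invariant measures}
The same threshold governs the number of ergodic measures of a minimal subshift. This number is finite when the complexity is non-superlinear \cite{Bo}. Cyr and Kra \cite{CK} showed that it can be uncountable just above that rate. Cecchi Bernales and Donoso \cite{CD} realized every Choquet simplex, and every strong orbit equivalence class, below any superlinear sequence (see also the later work \cite{CD2}). The next result explains the coincidence: at low complexity, a large spectrum requires many ergodic measures.

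\begin{theorem}\label{thm:measures}
Let $Y$ be a subshift with real letters, not necessarily minimal, such that
\begin{equation}\label{eq:summable}
\sum_{n\ge1}\frac{\log p_Y(n)}{n^2}<\infty .
\end{equation}
For Lebesgue almost every $E\in\Sigma(Y)$ there is an ergodic measure on $Y$ whose Lyapunov exponent at $E$ vanishes. If $Y$ is aperiodic and has at most countably many ergodic measures, then $\Sigma(Y)$ has measure zero.
\end{theorem}

In particular, Simon's conjecture holds for uniquely ergodic subshifts of complexity $O(\exp(n^\beta))$ with $\beta<1$. Hence, in contrast with \cite{CD}, one cannot prescribe the strong orbit equivalence class in Theorem~\ref{thm:intervals}. The closest earlier result that we know is the theorem of \cite{ADZ} that polynomial complexity and transitivity assumptions make the density of states measure singular.

Theorem~\ref{thm:measures} also applies to potentials with several frequencies. Call $g\colon\T^d\to\R$ a \emph{step function} if there are finitely many affine functions on $\R^d$ whose signs ($+$, $0$ or $-$) at a point of $[0,1)^d$ determine the value of $g$ there.

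\begin{theorem}\label{thm:torus}
Let $Tx=Ax+b$ be a uniquely ergodic map of $\T^d$, where $A$ is a unipotent integer matrix. Let $g$ be a step function that is not almost everywhere constant. For every $x\in\T^d$, the operator with potential $(g(T^nx))_{n\in\Z}$ has spectrum of measure zero.
\end{theorem}

All minimal translations and skew-shifts are of this form. For almost every translation of $\T^2$, Chaika, Damanik, Fillman and Gohlke \cite{CDFG} used special codings satisfying Boshernitzan's condition to show that every continuous function is a uniform limit of finitely valued functions with zero measure spectrum. Theorem~\ref{thm:torus} gives this in every dimension and for every minimal translation.

\subsection{Methods and organization}
Theorem~\ref{thm:intervals} rests on the main idea of \cite{CD}. Suppose that the words of each level of a construction are written as a few long runs of words of the previous level. Then the complexity is bounded by a linear function, with slope controlled by the number of words and runs (the repetition complexity of \cite{DDMP}). If these numbers can be fixed \emph{before} the lengths of the runs, then any superlinear bound can be met by making the runs long. In \cite{CD}, the object preserved while the runs grow is a dimension group. Here it is a compact set of energies in the spectrum.

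As in \cite{ADZ}, the runs are powers of a word whose transfer matrix is elliptic. The new point is that the length of a run enters only through a rotation, which we treat as an extra compact parameter. Jørgensen's inequality lets us steer the transfer matrices at every value of the parameters, so no energy is lost. Compactness then gives a finite list of patterns that serves all run lengths. Theorems~\ref{thm:rank} and~\ref{thm:measures} use a different argument, which combines Kotani's theorem with Boole's equality. Unlike \cite{Le,DL1}, it does not prove uniform convergence of the cocycle at every energy.

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:tools} contains the tools on transfer matrices and long runs, and Section~\ref{sec:proofs} proves the theorems. We write $\N=\{0,1,2,\dots\}$, and $\Leb$ for Lebesgue measure on $\R$.

\section{Preliminaries}\label{sec:prelim}

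\subsection{Subshifts and complexity}
A \emph{subshift} over a finite alphabet $\cA$ is a non-empty closed set $X\subset\cA^\Z$ with $SX=X$, where $S$ is the left shift. It is \emph{real} if $\cA\subset\R$, \emph{minimal} if all its orbits are dense, and \emph{aperiodic} if it has no periodic point. Its language $\cL(X)$ is the set of finite words occurring in its points, and $|w|$ is the length of a word $w$. We recall that two non-empty words commute exactly when they are powers of the same primitive word.

\subsection{Finite topological rank}\label{sub:rank}
An infinite minimal subshift $X$ has \emph{finite topological rank} if it has a Bratteli--Vershik model with a bounded number of vertices per level. Such a model gives nested clopen Kakutani--Rokhlin partitions of $X$ with at most $k$ towers each, which generate the topology and whose smallest heights tend to infinity.

\begin{theorem}[\cite{DDMP}]\label{thm:ddmp}
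An infinite minimal subshift of non-superlinear complexity has finite topological rank.
\end{theorem}

\subsection{Transfer matrices and the spectrum}
For a real word $w=w_1\cdots w_n$ and $E\in\R$, put
\[M_w(E)=\begin{pmatrix}E-w_n&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-w_1&-1\\1&0\end{pmatrix}\in\SL .\]
Thus $M_{ww'}=M_{w'}M_w$. For a real subshift $Y$, let $\Sigma(Y)$ be the union of the spectra of the operators $H_y$, $y\in Y$. This set is compact. If $Y$ is minimal, it is the spectrum of each $H_y$ and has no isolated points. The spectrum of the periodic potential $\cdots www\cdots$ is $\{E:|\tr M_w(E)|\le2\}$, a finite union of non-degenerate compact intervals. We refer to \cite{DF} for these facts and for the standard formulas below.

\begin{theorem}[Johnson \cite{Jo}; see also \cite{Zh,DF}]\label{thm:johnson}
For a real subshift $Y$ and $E\in\R$, the following are equivalent.
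\begin{enumerate}
\item $E\notin\Sigma(Y)$.
\item There are $c>0$ and $\rho>1$ with $\|M_w(E)\|\ge c\rho^{|w|}$ for all $w\in\cL(Y)$.
\item For no $y\in Y$ does the equation $H_y\psi=E\psi$ have a non-zero bounded solution.
\end{enumerate}
\end{theorem}

\subsection{Green's functions}
Let $H_w$ be the $n\times n$ tridiagonal matrix with diagonal $w$ and with ones next to the diagonal. Put $D_w(E)=\det(E-H_w)$, and $D_w=1$ if $w$ is empty. Then
\begin{equation}\label{eq:entries}
M_w=\begin{pmatrix}D_{w_1\cdots w_n}&-D_{w_2\cdots w_n}\\ D_{w_1\cdots w_{n-1}}&-D_{w_2\cdots w_{n-1}}\end{pmatrix},
\end{equation}
where the last entry is read as $0$ if $n=1$. When $D_w(E)\ne0$, let $G_w(i,j)$ denote the entries of $(H_w-E)^{-1}$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
|G_w(i,j)|=\frac{|D_{w_1\cdots w_{i-1}}|\,|D_{w_{j+1}\cdots w_n}|}{|D_w|}\qquad(i\le j).
\end{equation}
Boole's equality (see \cite[Chapter 8]{AW}) states that for a unit vector $e$ and $t>0$, the set of $E$ with $|\langle e,(H_w-E)^{-1}e\rangle|>t$ has measure $2/t$. For $i\neq j$, the entry $G_w(i,j)$ is half the difference of the two such functions given by $e=(\delta_i\pm\delta_j)/\sqrt2$. So for all $w$, $i$ and $j$,
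\begin{equation}\label{eq:boole}
\Leb\{E:|G_w(i,j)|>t\}\le4/t .
\end{equation}

\subsection{Lyapunov exponents}
Let $\mu$ be an invariant probability measure on a real subshift $Y$. Its \emph{Lyapunov exponent} is
\[L_\mu(E)=\lim_{n\to\infty}\frac1n\int\log\|M_{y_0\cdots y_{n-1}}(E)\|\,d\mu(y)\ \ge0 .\]
Its \emph{density of states} is the compactly supported probability measure $\nu_\mu$ on $\R$ whose $m$th moment is $\int\langle\delta_0,H_y^m\delta_0\rangle\,d\mu(y)$. Both are the averages of the corresponding objects over the ergodic components of $\mu$. They are related by the Thouless formula
\[L_\mu(E)=\int\log|E-s|\,d\nu_\mu(s).\]

\begin{theorem}[Kotani \cite{Ko}]\label{thm:kotani}
If $\mu$ is an ergodic measure on a real subshift and is not carried by a periodic orbit, then $L_\mu(E)>0$ for Lebesgue almost every $E$.
\end{theorem}

By Fubini's theorem, the conclusion holds for every invariant measure on an aperiodic real subshift.

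\section{Transfer matrices and long runs}\label{sec:tools}

\subsection{Flexible pairs}
The group $\SL$ acts on the hyperbolic upper half-plane $\HH$. A matrix $A$ is \emph{elliptic} if $|\tr A|<2$. It then has a unique fixed point $z(A)\in\HH$, which depends continuously on $A$. The stabilizer $\Rot(A)$ of this point is conjugate to $\mathrm{SO}(2)$, and it is the centralizer of $A$.

\begin{definition}
A pair $(A,B)\in\SL^2$ is \emph{flexible} if $A$ is elliptic, the hyperbolic distance $r$ between $z(A)$ and $Bz(A)$ is positive, and the order of $A$ (possibly infinite) exceeds $13\cosh(r/2)$.
\end{definition}

The elliptic matrices of order below a given bound are those whose trace lies in a certain finite set. Hence the flexible pairs form an open subset of $\SL^2$. This subset is clearly non-empty, and the two matrices of a flexible pair never commute.

\begin{lemma}\label{lem:dense}
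If $(A,B)$ is flexible and $R\in\Rot(A)$, then the matrices $RA^sB$, $s\in\N$, generate a dense subsemigroup of $\SL$.
\end{lemma}

\begin{proof}
After a conjugation, $z(A)=i$ and $\Rot(A)$ is the group of rotation matrices $R_\theta$. Put $c=\cosh(r/2)$, and let $\Gamma$ be the closure of the semigroup. There is an integer $q>13c$ such that, for $\alpha=2\pi/q$, the rotation $R_\alpha$ lies in the closure of $\{A^s:s\in\N\}$. Indeed, take the order of $A$ if it is finite, and any large integer otherwise. Then $\alpha<1/(2c)$, and $\Gamma$ contains $R_\alpha^jRB$ for all $j\in\Z$.

The squares of the entries of $B$ add up to $2\cosh r$. It follows that $\tr(R_\theta B)=2c\cos(\theta-\theta_0)$ for some $\theta_0$, so $R_\theta B$ is elliptic for all $\theta$ in an open arc of length $2/c$. Therefore some $g=R_\alpha^jRB$ is elliptic. Its inverse is a limit of its positive powers, so $g^{-1}\in\Gamma$ and $R_\alpha=(R_\alpha g)g^{-1}\in\Gamma$. As $R_\alpha$ has finite order, $\Gamma$ contains the closed group $\Gamma_0$ generated by $g$ and $R_\alpha$.

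The matrix $g$ moves $i$ by the distance $r>0$, so $\Gamma_0$ fixes no point of $\HH$. Since $q>13$, it preserves no set of one or two boundary points. Thus $\Gamma_0$ is non-elementary. Writing $R_\alpha=\cos\alpha\,I+\sin\alpha\,R_{\pi/2}$, one finds $\tr[R_\alpha,g]=2\cos^2\alpha+2\sin^2\alpha\cosh r$. Hence
\[|\tr^2R_\alpha-4|+|\tr[R_\alpha,g]-2|=4c^2\sin^2\alpha<1 .\]
Jørgensen's inequality \cite{Jor} says that the left side is at least $1$ for two generators of a non-elementary discrete group. So $\Gamma_0$ is not discrete, and its Lie algebra $\mathfrak h$ is non-zero.

Write $\mathfrak{sl}_2(\R)=\mathfrak k\oplus\mathfrak p$, with $\mathfrak k$ the antisymmetric and $\mathfrak p$ the symmetric matrices. Conjugation by $R_\alpha$ fixes $\mathfrak k$ and rotates the plane $\mathfrak p$ by $2\alpha\in(0,\pi)$. Hence $\mathfrak h$ is $\mathfrak k$, $\mathfrak p$ or $\mathfrak{sl}_2(\R)$. But $\mathfrak p$ is not a subalgebra, and $g$ does not normalize $\mathfrak k$ because $gi\ne i$. We conclude that $\Gamma_0=\SL$.
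\end{proof}

\begin{lemma}\label{lem:energies}
Let $u,c$ be real words with $uc\ne cu$. Then $(M_u(E),M_c(E))$ is flexible for all but countably many of the energies $E$ with $|\tr M_u(E)|\le2$.
\end{lemma}

\begin{proof}
The polynomial $\tr M_u$ is not constant, so $M_u(E)$ is elliptic of infinite order at all but countably many of these energies. At such an energy the pair is flexible unless $M_{uc}(E)=M_{cu}(E)$. Now the polynomial matrix $M_w$ determines $w$. Indeed,
\[D_{w_1\cdots w_n}=(E-w_n)D_{w_1\cdots w_{n-1}}-D_{w_1\cdots w_{n-2}},\]
so Euclid's algorithm applied to the first column of \eqref{eq:entries} recovers $w_n,\dots,w_1$. Thus $M_{uc}(E)=M_{cu}(E)$ for only finitely many $E$.
\end{proof}

\subsection{Templates}
Let $W=\{w^{(1)},\dots,w^{(m)}\}$ be an enumerated set of non-empty words. A \emph{template over $W$} is a tuple $\tau=(u;c_1,s_1,\dots,c_r,s_r)$ with $u,c_j\in W$ and $s_j\in\N$, such that $r\ge m$ and $c_j=w^{(j)}$ for $j\le m$. For each integer $N\ge1$ it defines the word
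\[\tau(N)=c_1\,u^{N+s_1}\,c_2\,u^{N+s_2}\cdots c_r\,u^{N+s_r}.\]
The essential feature of the next statement is that $\cT$ does not depend on $N$.

\begin{proposition}\label{prop:templates}
Let $K$ be a compact metric space. For each concatenation $w$ of words of $W$, let $\kappa\mapsto M_\kappa(w)$ be a continuous map from $K$ to $\SL$, with $M_\kappa(ww')=M_\kappa(w')M_\kappa(w)$. Assume that for each $\kappa\in K$ there are $u,c\in W$ such that $(M_\kappa(u),M_\kappa(c))$ is flexible.

Then for each non-empty open set $U\subset\SL$ there is a finite set $\cT$ of templates over $W$ such that, for every $\kappa\in K$ and every $N\ge1$, some $\tau\in\cT$ satisfies $M_\kappa(\tau(N))\in U$.
\end{proposition}

\begin{proof}
Flexibility is an open condition, so $K$ is a finite union of compact sets on each of which a single pair $u,c$ works. We may therefore assume that one pair works on all of $K$. Write $A_\kappa=M_\kappa(u)$. Since $z(A_\kappa)$ is continuous in $\kappa$, the set
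\[\widehat K=\{(\kappa,R):\kappa\in K,\ R\in\Rot(A_\kappa)\}\]
is compact. For a template $\tau=(u;c_1,s_1,\dots,c_r,s_r)$, define a continuous map on $\widehat K$ by
\[\Phi_\tau(\kappa,R)=\bigl(RA_\kappa^{s_r}M_\kappa(c_r)\bigr)\cdots\bigl(RA_\kappa^{s_1}M_\kappa(c_1)\bigr).\]

Fix $(\kappa,R)\in\widehat K$, and let $P$ be the value of this product for the template $(u;w^{(1)},0,\dots,w^{(m)},0)$. By Lemma~\ref{lem:dense}, some product of matrices $RA_\kappa^sM_\kappa(c)$ lies in the open set $UP^{-1}$. Appending the corresponding pairs $(c,s)$, we get a template $\tau$ with $\Phi_\tau(\kappa,R)\in U$.

So the open sets $\Phi_\tau^{-1}(U)$ cover $\widehat K$. Let $\cT$ index a finite subcover. It has the required property because $(\kappa,A_\kappa^N)\in\widehat K$ and $M_\kappa(\tau(N))=\Phi_\tau(\kappa,A_\kappa^N)$ for all $N\ge1$.
\end{proof}

The following complexity bound is of the type used in \cite{DDMP,CD}.

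\begin{lemma}\label{lem:complexity}
Let $W_0=\cA$ and let $1\le N_0<N_1<\cdots$ be integers. For $n\in\N$, let $\cT_n$ be a non-empty finite set of templates over $W_n$, and let $W_{n+1}=\{\tau(N_n):\tau\in\cT_n\}$. Let $X$ be the set of sequences all of whose finite subwords occur in words of $\bigcup_nW_n$. Then $X$ is a minimal subshift, $W_n\subset\cL(X)$ for all $n$, and
\[p_X(\ell)\le C_n\ell\quad\text{for }N_n\le\ell<N_{n+1},\qquad\text{where }C_n=|\cT_n|^3\Bigl(1+3\max_{\tau\in\cT_n}|\tau(1)|\Bigr).\]
\end{lemma}

\begin{proof}
The words of $W_{n+1}$ have length at least $N_n$, so $X$ is non-empty. Every word of $W_n$ occurs in every word of $W_{n+1}$. Hence each word of $\cL(X)$ occurs in a word of $W_j$ for all large $j$, and these are concatenations of words of $W_{n+1}$. It follows that each word of $W_n$ occurs with bounded gaps in every point of $X$. This proves the first two assertions.

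Let $N_n\le\ell<N_{n+1}$, and put $d=\max_{\tau\in\cT_n}|\tau(1)|$. The words of $W_{n+1}$ have length at most $dN_n\le d\ell$. For $j\ge n+2$, a word of $W_j$ is a concatenation of blocks $cu^t$ with $c,u\in W_{n+1}$ and $t>\ell$. So every word of length $\ell$ in $\cL(X)$ occurs in $u^\ell cv^\ell$ for some $u,c,v\in W_{n+1}$. For a given triple, at most $|u|$ distinct words of length $\ell$ lie inside $u^\ell$, at most $|v|$ lie inside $v^\ell$, and at most $|c|+\ell$ meet $c$. The total is at most $(3d+1)\ell$, and there are at most $|\cT_n|^3$ triples.
\end{proof}

\subsection{Growth of determinants}
The last tool is needed for Theorem~\ref{thm:rank}.

\begin{lemma}\label{lem:growth}
Let $Y$ be an aperiodic real subshift, $I$ a compact interval and $t>0$. Then $\Leb\{E\in I:|D_w(E)|\le t\}\to0$ as $|w|\to\infty$ with $w\in\cL(Y)$.
\end{lemma}

\begin{proof}
Take words $w^k\in\cL(Y)$ of lengths $n_k\to\infty$. It is enough to prove convergence along a subsequence. Choose $y^k\in Y$ with $y^k_0\cdots y^k_{n_k-1}=w^k$. We may assume that the measures $n_k^{-1}\sum_{j<n_k}\delta_{S^jy^k}$ converge to an invariant measure $\mu$.

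Let $\nu_k$ be the normalized counting measure of the eigenvalues of $H_{w^k}$. All but at most $2m$ of the diagonal entries of $H_{w^k}^m$ agree with the corresponding entries of $H_{y^k}^m$. So the moments of $\nu_k$ converge to those of $\nu_\mu$. Since the supports lie in a fixed compact interval, $\nu_k\to\nu_\mu$ weakly. The map $s\mapsto\log|\cdot-s|$ is continuous from that interval to $L^1(I)$. Therefore
\[\frac1{n_k}\log|D_{w^k}|=\int\log|\cdot-s|\,d\nu_k(s)\longrightarrow L_\mu\quad\text{in }L^1(I).\]
The limit is positive almost everywhere by Theorem~\ref{thm:kotani}, whereas $n_k^{-1}\log t\to0$. The lemma follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Building a subshift with intervals in its spectrum}
We apply Proposition~\ref{prop:templates} at each level to a compact set of pairs (sampling function, energy). These sets increase with the level, and a pair that has entered one of them stays in the spectrum.

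\begin{proof}[Proof of Theorem~\ref{thm:intervals}]
Let $F_k$ be the finite-dimensional space of real functions on $\cA^\Z$ that depend only on $x_0,\dots,x_{k-1}$, with the supremum norm. Thus $F_k\subset F_{k+1}$. Composing $f$ with the shift does not change $X_f$, so it suffices to prove (2) for $f\in\bigcup_kF_k$. Fix non-empty bounded open sets $U_1,U_2\subset\SL$ such that all pairs in $U_1\times U_2$ are flexible.

\smallskip
\emph{Notation for a level.} We construct sets $W_n$ as in Lemma~\ref{lem:complexity}, each with a fixed enumeration. Let $e_n$ be the first word of $W_n$. Let $\pi_0$ be the empty word and $\pi_{n+1}=e_n\pi_n$. By induction, $\pi_n$ is a common prefix of the words of $W_n$, it is a prefix of $\pi_{n+1}$, and $|\pi_n|\ge n$.

For $f\in F_{n+1}$ and a concatenation $w$ of words of $W_n$, let $f[w]$ be the real word obtained by evaluating $f$ at the first $|w|$ positions of $w\pi_n$. Then $f[ww']=f[w]f[w']$, and the definitions at different levels agree. For $\kappa=(f,E)$ put $M_\kappa(w)=M_{f[w]}(E)$. Define
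\begin{align*}
O_n&=\{\kappa\in F_{n+1}\times\R:(M_\kappa(u),M_\kappa(c))\text{ is flexible for some }u,c\in W_n\},\\
Z_n&=\{f\in F_{n+1}:f[uc]=f[cu]\text{ for all }u,c\in W_n\}.
\end{align*}
The set $O_n$ is open, $Z_n$ is a linear subspace, and $Z_n\subset Z_{n+1}$. For $n\ge1$ we also use the compact sets
\begin{align*}
Q_n&=\bigcup_{k\le n+1}\{f\in F_k:\|f\|\le n,\ \dist(f,Z_n\cap F_k)\ge1/n\},\\
B_n&=\{(f,E)\in Q_n\times\R:|\tr M_{f[e_n]}(E)|\le2\}.
\end{align*}

\smallskip
\emph{The induction.} Along with the $W_n$ we construct non-empty compact sets $K_0\subset K_1\subset\cdots$ such that
\begin{enumerate}
\item[(a)] $K_n\subset O_n$;
\item[(b)] if $n\ge1$ and $\kappa\in K_{n-1}$, then $M_\kappa(w)\in U_1$ for some $w\in W_n$;
\item[(c)] if $n\ge1$ and $(f,E)\in B_n$, then there is $E'$ with $|E'-E|<1/n$ such that $(f,E')$ is an interior point of $K_n$ in $F_{n+1}\times\R$.
\end{enumerate}
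Start with $W_0=\cA$ and $f_0(x)=x_0$. By Lemma~\ref{lem:energies} applied to pairs of distinct letters, the open set $\{E:(f_0,E)\in O_0\}$ contains all but countably many points of $\cA+[-2,2]$. Choose in it a non-empty finite union $J$ of compact intervals that covers $\cA+[-2,2]$ up to measure less than $\varepsilon$. Put $K_0=\{f_0\}\times J$.

Suppose that $W_n$ and $K_n$ are defined. Apply Proposition~\ref{prop:templates} to $K_n$, once with $U_1$ and once with $U_2$, and let $\cT_n$ be the union of the two sets of templates. This fixes the constant $C_n$ of Lemma~\ref{lem:complexity}. Only now do we choose the run length. Take $N_n$ larger than all previous run lengths, and so large that
\begin{equation}\label{eq:choice}
\frac{C_n\ell}{p_\ell}\le\frac1{n+1}\qquad\text{for all }\ell\ge N_n .
\end{equation}
Let $W_{n+1}=\{\tau(N_n):\tau\in\cT_n\}$. For each $\kappa\in K_n$, this set has a word with matrix in $U_1$ and a word with matrix in $U_2$. So (b) holds at level $n+1$, and $K_n\subset O_{n+1}$.

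It remains to enlarge $K_n$. Let $(f,E)\in B_{n+1}$. Since $f\notin Z_{n+1}$, there is $c\in W_{n+1}$ such that $f[c]$ does not commute with $f[e_{n+1}]$; otherwise all the words $f[c]$ would be powers of one primitive word. By Lemma~\ref{lem:energies} there is $E'$ with $|E'-E|<1/(n+1)$ and $(f,E')\in O_{n+1}$. Choose a bounded open neighbourhood $V\times V'$ of $(f,E')$ whose closure lies in $O_{n+1}$. The sets
\[V\times\bigl(E'-\tfrac1{n+1},\,E'+\tfrac1{n+1}\bigr)\]
obtained in this way cover $B_{n+1}$. Take a finite subcover, and let $K_{n+1}$ be the union of $K_n$ and the closures of the corresponding sets $V\times V'$. Then (a) and (c) hold at level $n+1$.

\smallskip
\emph{The subshift.} Let $X$ be the minimal subshift given by Lemma~\ref{lem:complexity}. That lemma and \eqref{eq:choice} prove (1). Note that $w\pi_n\in\cL(X)$ for each $w\in W_n$, since $w$ is followed by a word of $W_n$ inside every word of $W_{n+1}$.

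Suppose that $X$ is a periodic orbit of least period $q$, and take $n\ge q$. Any two occurrences of $\pi_n$ in a point of $X$ differ by a multiple of $q$. Since $w\pi_n$ begins and ends with $\pi_n$, every $w\in W_n$ is a power of the prefix of length $q$ of $\pi_n$. The words of $W_n$ then commute, so $O_n$ is empty, contradicting (a). Thus $X$ is aperiodic.

\smallskip
\emph{The spectrum.} Let $(f,E)\in K_n$. By (b), for each $j>n$ there is $w\in W_j$ with $M_{f[w]}(E)\in U_1$. These words $f[w]$ belong to $\cL(X_f)$, their lengths tend to infinity, and their matrices stay bounded. Theorem~\ref{thm:johnson} gives
\begin{equation}\label{eq:inspectrum}
(f,E)\in\bigcup_nK_n\quad\Longrightarrow\quad E\in\Sigma(X_f).
\end{equation}
In particular $J\subset\Sigma(X)$, which is (3).

To prove (2), fix $f\in F_k$. If $f\in Z_n$ for some $n$, then the words $f[w]$, $w\in W_n$, are powers of one word. In that case $X_f$ is a periodic orbit, and its spectrum is a finite union of non-degenerate compact intervals. Assume now that $f$ lies in no $Z_n$. The subspaces $Z_n\cap F_k$ increase, so they are eventually constant. Hence $f\in Q_n$ for all large $n$.

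Let $E_0\in\Sigma(X_f)$ and $\delta>0$. There are $y\in X_f$ and a finitely supported unit vector $\psi$ with $\|(H_y-E_0)\psi\|<\delta$. This norm depends only on a finite subword of $y$. By minimality, that subword occurs in $f[e_n]$ for all large $n$. So the periodic potential with period word $f[e_n]$ has a point $E$ of its spectrum within $\delta$ of $E_0$, and $(f,E)\in B_n$. By (c) and \eqref{eq:inspectrum}, $\Sigma(X_f)$ has an interior point within $\delta+1/n$ of $E_0$. As $\Sigma(X_f)$ is closed, this proves (2).
\end{proof}

\subsection{Spectra of measure zero}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $Y=X_f$, and let $I$ be a compact interval containing $\Sigma(Y)$. Since $Y$ is aperiodic, $X$ is infinite, and by Theorem~\ref{thm:ddmp} it has finite topological rank. The function $f$ is constant on the atoms of all sufficiently fine partitions from Section~\ref{sub:rank}. Reading $f$ along the towers, we obtain for every $\ell\ge2$ a set $W\subset\cL(Y)$ of at most $k$ words, each of length at least $\ell$, such that every $y\in Y$ is a bi-infinite concatenation of words of $W$. Here $k$ does not depend on $\ell$.

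Write $w^\circ$ for $w$ with its first letter removed, and fix $t>0$. Call $E$ \emph{good} if for all $v,w\in W$,
\[|D_{w^\circ}(E)|>4t,\qquad D_{v^\circ w}(E)\ne0,\qquad|G_{v^\circ w}(|v|,|v|)|\le t .\]
We claim that no good energy lies in $\Sigma(Y)$. Let $E$ be good, let $y\in Y$, and let $\psi$ be a bounded solution of $H_y\psi=E\psi$. Let $(a_j)_{j\in\Z}$ be the starting positions of the words in a decomposition of $y$, and let $v,w$ be the words starting at $a_{j-1}$ and $a_j$. The sites strictly between $a_{j-1}$ and $a_{j+1}$ carry the word $z=v^\circ w$, in which $a_j$ has index $i=|v|$. Restricting the equation to these sites gives
\[\psi(a_j)=-G_z(i,1)\,\psi(a_{j-1})-G_z(i,|z|)\,\psi(a_{j+1}).\]
By \eqref{eq:cramer},
\[|G_z(i,1)|=\frac{|G_z(i,i)|}{|D_{v^\circ}|}\le\frac14,\qquad|G_z(i,|z|)|=\frac{|G_z(i,i)|}{|D_{w^\circ}|}\le\frac14 .\]
Thus $\sup_j|\psi(a_j)|\le\frac12\sup_j|\psi(a_j)|$, and $\psi$ vanishes at every $a_j$. Since $D_{w^\circ}(E)\ne0$ for all $w\in W$, it also vanishes between these positions. The claim now follows from Theorem~\ref{thm:johnson}.

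By the claim and \eqref{eq:boole},
\[\Leb\Sigma(Y)\le\sum_{w\in W}\Leb\{E\in I:|D_{w^\circ}(E)|\le4t\}+\frac{4k^2}{t}.\]
The sum has at most $k$ terms, so it tends to $0$ as $\ell\to\infty$ by Lemma~\ref{lem:growth}. Letting then $t\to\infty$, we get $\Leb\Sigma(Y)=0$. As $\Sigma(Y)$ is compact and has no isolated points, it is a Cantor set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
If (1) holds, then every $Y$ with $p_Y(n)=O(p_n)$ has non-superlinear complexity, and Theorem~\ref{thm:rank} gives (2) and (3). If (1) fails, then $n/p_n\to0$, and the subshift of Theorem~\ref{thm:intervals} violates both (2) and (3).
\end{proof}

For Theorem~\ref{thm:measures} we apply \eqref{eq:boole} to all words at once. This makes the logarithm of the norm nearly additive at almost every energy. Condition \eqref{eq:summable} allows the errors to be summed over all scales, as in the lemma of de Bruijn and Erd\H{o}s on nearly subadditive sequences \cite{BE}.

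\begin{proof}[Proof of Theorem~\ref{thm:measures}]
By \eqref{eq:boole}, the set of $E$ such that $|G_w(i,j)|>n^4p_Y(n)$ for some $w\in\cL(Y)$ of length $n$ and some $i,j$ has measure at most $4/n^2$. By the Borel--Cantelli lemma, almost every $E$ has the following property: no $D_w$ with $w\in\cL(Y)$ vanishes at $E$, and there is $C\ge1$ such that
\[|G_w(i,j)|\le\gamma(|w|)\quad\text{for all }w\in\cL(Y)\text{ and all }i,j,\qquad\text{where }\gamma(n)=Cn^4p_Y(n).\]
Fix such an $E$, and let $b\ge1$ bound the norms of the one-letter transfer matrices. It also bounds the norms of their inverses.

By \eqref{eq:cramer}, deleting the first or the last letter of $w$ multiplies $|D_w|$ by at most $\gamma(|w|)$. Since $\gamma$ is non-decreasing, \eqref{eq:entries} gives $\|M_w\|\le2\gamma(n)^2|D_w|$ whenever $w\in\cL(Y)$ and $|w|\le n$. Let $uv\in\cL(Y)$ have length $n$, with $u$ non-empty, and let $u'$ be $u$ without its last letter. By \eqref{eq:cramer} with $i=j=|u|$,
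\[\|M_u\|\,\|M_v\|\le4b\,\gamma(n)^4|D_{u'}D_v|\le4b\,\gamma(n)^5|D_{uv}|\le4b\,\gamma(n)^5\|M_{uv}\| .\]
Put $h_n(y)=\log\|M_{y_0\cdots y_{n-1}}\|\ge0$ and $\varphi(n)=\log(4b\gamma(n)^5)$. We have shown that
\begin{equation}\label{eq:super}
h_{n+m}(y)\ge h_n(y)+h_m(S^ny)-\varphi(n+m)\qquad(y\in Y,\ n\ge1,\ m\ge0).
\end{equation}
The function $\varphi$ is non-decreasing, so \eqref{eq:summable} implies that $\eta_k=\sum_{j>k}2^{-j}\varphi(2^j)$ is finite and tends to $0$. In particular $\varphi(n)=o(n)$.

For $m>k$, repeated halving in \eqref{eq:super} yields
\[h_{2^m}(y)\ge\sum_{0\le i<2^{m-k}}h_{2^k}(S^{i2^k}y)-2^m\eta_k .\]
Apply this to $S^ty$ for $0\le t<2^k$, use $h_{2^m}(S^ty)\le h_{2^m}(y)+2t\log b$, and average over $t$. We obtain
\begin{equation}\label{eq:average}
\frac1{2^m}\sum_{0\le t<2^m}\frac{h_{2^k}(S^ty)}{2^k}\le\frac{h_{2^m}(y)}{2^m}+\eta_k+2^{k+1-m}\log b .
\end{equation}

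Assume now that $E\in\Sigma(Y)$. By Theorem~\ref{thm:johnson} there are $y^i\in Y$ and $n_i\to\infty$ with $h_{n_i}(y^i)=o(n_i)$. Choose $m_i$ with $n_i/2<2^{m_i}\le n_i$. By \eqref{eq:super},
\[h_{2^{m_i}}(y^i)\le h_{n_i}(y^i)+\varphi(n_i)=o(2^{m_i}).\]
Let $\mu$ be a limit point of the measures $2^{-m_i}\sum_{t<2^{m_i}}\delta_{S^ty^i}$. It is invariant. Since $h_{2^k}$ is continuous, \eqref{eq:average} gives $2^{-k}\int h_{2^k}\,d\mu\le\eta_k$ for all $k$. Hence $L_\mu(E)=0$, and the same holds for almost every ergodic component of $\mu$. This is the first assertion.

Thus, up to a null set, $\Sigma(Y)$ is contained in the union of the sets $\{E:L_\mu(E)=0\}$ over the ergodic measures $\mu$. If $Y$ is aperiodic, each of these sets is null by Theorem~\ref{thm:kotani}. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $Y$ be the closure of the set of sequences $(g(T^nx))_{n\in\Z}$, $x\in\T^d$. We check the hypotheses of Theorem~\ref{thm:measures}.

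Lift $T$ to an affine map of $\R^d$. As $A$ is unipotent, $T^j([0,1)^d)$ meets only polynomially many (in $j$) integer translates of the unit cube. Pull back by $T^j$ the faces of these cubes and the corresponding translates of the hyperplanes that define $g$. We see that the word $g(x)g(Tx)\cdots g(T^{n-1}x)$ is determined by the signs at $x\in[0,1)^d$ of polynomially many (in $n$) affine functions. Since $m$ affine functions on $\R^d$ have $O(m^d)$ sign patterns, $p_Y$ is bounded by a polynomial.

The same description shows that the set of $x$ producing a given word has a boundary of measure zero. The unique invariant measure of $T$ is Haar measure, so the frequency of visits to this set converges uniformly in the starting point. Hence $Y$ is uniquely ergodic.

Finally, $T$ is minimal because its unique invariant measure has full support. Since $\T^d$ is connected, $T^q$ is minimal for every $q\ge1$. There are non-empty open sets $V_1,V_2$ on which $g$ takes two different constant values. Any $y\in Y$ is a limit of codings of points that converge to some $x$, and then $y_n=g(T^nx)$ whenever $T^nx\in V_1\cup V_2$. The orbit $(T^{qn}x)_{n\in\Z}$ visits both sets, so $y$ does not have period $q$. Thus $Y$ is aperiodic, and $\Leb\Sigma(Y)=0$.
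\end{proof}

We do not know whether an aperiodic, minimal and uniquely ergodic subshift can have spectrum of positive measure. By Theorem~\ref{thm:measures}, its complexity would have to violate \eqref{eq:summable}. It would be interesting to decide whether that condition can be relaxed to zero entropy.

\end{document}
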